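\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\cO{{\mathcal O}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cT{{\mathcal T}}
\def\cP{{\mathcal P}}
\def\bm{{\mathbf m}}
\def\bn{{\mathbf n}}
\def\ff{{\mathsf f}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mm}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\std}{std}
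\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\PGSO}{PGSO}

\begin{document}
\title[Central Spin $L$-values]{Central values of Spin $L$-functions on $\GSO_{12}$ and $\GSp_{10}$ via a non-unique model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the half-spin $L$-function of a generic cuspidal representation of $\PGSO_{12}$ is nonzero at the center, then a period of Ginzburg--Rallis type is nonzero on a nearly equivalent representation of a quaternionic inner form. We deduce a corresponding statement for the Spin $L$-function on $\PGSp_{10}$. This is one direction of a conjecture of Wan and Zhang; the number field and the ramified local components are arbitrary. The period is built from a Fourier coefficient whose local model is not unique. We control this coefficient on $\PGSO_{4n}$, for every $n$, by a comparison of relative trace formulas, and we prove the fundamental lemma of this comparison for the whole spherical Hecke algebra.
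\end{abstract}

\maketitle

\section{Introduction}
We relate the central values of two Spin $L$-functions of degree $32$, those of $\PGSO_{12}$ and $\PGSp_{10}$, to periods of automorphic forms. For $\PGSp_6$ the Spin representation is orthogonal and the point of interest is $s=1$. Pollack and Shah \cite{PS} used a Fourier coefficient with a non-unique model to show, for a large class of cusp forms, that a pole there produces a nonzero period. For our two groups the representation is symplectic and the point of interest is $s=1/2$. Wan and Zhang \cite{WZ} conjecture that the value there is nonzero exactly when a certain period, again formed from a non-unique Fourier coefficient, is nonzero on some quaternionic inner form. They compute the unramified local periods and study the local multiplicities.

The prototype of this conjecture is Jacquet's conjecture on triple products, proved by Harris and Kudla \cite{HK}. Ginzburg and Rallis \cite{GR} proposed an analogue for the exterior cube on $\GL_6$, and there Pollack, Wan, and Zydor \cite{PWZ} studied the implication from the period to the $L$-value on the split group. Mao, Wan, and Zhang \cite{MWZ} treat the periods dual to ours. We prove the implication from the $L$-value to the period.

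\subsection{The periods}
Let $F$ be a number field with adele ring $\A$, fix a nontrivial character $\psi$ of $F\backslash\A$, and write $[X]=X(F)\backslash X(\A)$. A quaternion algebra $D$, possibly split, determines an inner form $G_D$ of $G=\PGSO_{4n}$. It has a parabolic subgroup $P=MU$ with $M=((D^\times)^n\times\GL_1)/\GL_1$. The radical $U$ carries a character $\psi_U$, attached to the unipotent class $(2n\ 2n)$, whose stabilizer in $M$ is a diagonal copy of $PD^\times=D^\times/\GL_1$. For $n=3$ the period of Wan and Zhang is
\[\cP(\phi)=\int_{[PD^\times]}\int_{[U]}\phi(ud)\psi_U(u)^{-1}\,du\,dd.\]
Let $\Spin$ be the half-spin representation of $\Spin_{12}(\C)$ whose restriction to the subgroup $\SL_2(\C)^3$ of the dual of $M$ contains $\C^2\otimes\C^2\otimes\C^2$. Here is our main result.

\begin{theorem}\label{thm:main}
Let $\pi$ be a globally generic cuspidal representation of $\PGSO_{12}(\A)$. Let $S$ be a finite set of places containing the archimedean places, those above $2,3,5,7$, and those where $\pi$ or $\psi$ is ramified. Suppose that $L^S(1/2,\pi,\Spin)\neq0$. Then there are a quaternion algebra $D$, split outside $S$, and a representation $\pi_D$ in the discrete spectrum of $G_D$, such that $\pi_{D,v}\cong\pi_v$ for all $v\notin S$ and $\cP$ is nonzero on $\pi_D$. The representation $\pi_D$ is cuspidal if $D$ is split or if $\pi_v$ is tempered for one $v\notin S$.
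\end{theorem}

The conjecture in \cite{WZ} concerns tempered $\pi$. For these, our hypothesis just says that the complete $L$-function is nonzero at $1/2$. We do not prove the opposite implication or the uniqueness of $D$, and we do not evaluate the local constants in the refined conjecture of \cite{WZ}.

Theorem \ref{thm:main} follows from an identity valid for every $n$. The group $G$ contains a Shalika subgroup with reductive part $\PGSp_{2n}$. The Shalika coefficient of a cusp form is a function on $\GSp_{2n}$, so it has a theta lift to $\GSO(D)=(D^\times\times D^\times)/\GL_1$. Theorem \ref{thm:spectral} says, in the language of relative characters, that
\[(\text{Whittaker coefficient})\cdot(\text{theta lift of the Shalika coefficient})(d_1,d_2)\]
equals the product of two $\psi_U$-coefficients on $G_D$, evaluated at $d_1$ and $d_2$. For $n=1$ this is Shimizu's realization of the Jacquet--Langlands correspondence. For $n>1$ the $(U,\psi_U)$-models are in general infinite dimensional, and we make no use of any uniqueness for them.

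\subsection{Overview of proof}
When $n=3$, Ginzburg \cite{Gi} represents $L^S(s,\pi,\Spin)$ by integrating the Shalika coefficient against a Siegel Eisenstein series on $\GSp_6$. At the center, the Siegel--Weil formula turns this into the integral of the theta lift over $[PD^\times]^2$. Our identity then gives the square of $\cP$. This is the strategy of \cite{HK}, with Theorem \ref{thm:spectral} in the role of Shimizu's theorem.

We prove the identity by comparing two relative trace formulas whose regular terms are both indexed by $M(F)$. (For a recent trace formula approach to the orthogonal Gross--Prasad period, see \cite{MaoWan}.) There are three local steps.

First, we compute how the doubling gamma factor acts on the two kinds of orbital integrals, and we find the same operator. The calculation reduces to an analogue of Jacquet's inversion formula for Kloosterman integrals \cite{Ja}. It shows that matching is preserved by functions of the standard Langlands parameter.

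Second, we deduce the fundamental lemma from the easy matching of dominant parahoric double cosets. This needs a freeness property of the spherical Gelfand--Graev module, which we prove using configurations of vertices in a tree.

Third, we show that test functions supported on the open orbit detect Ginzburg's integral at every ramified place. This makes a full smooth transfer unnecessary.

\subsection{Applications}
The inner form of $\PGSp_{10}$ attached to $D$ has a period $\cP'$, built in the same way from the class $(5\ 5)$; see Section \ref{sec:sp}. The two local models are linked by the theta correspondence \cite{GZ,WZ}, and a global version of this link gives the following.

\begin{theorem}\label{thm:sp}
Let $\sigma$ be a globally generic cuspidal representation of $\PGSp_{10}(\A)$, and choose $S$ as in Theorem \ref{thm:main}. Assume that $\sigma$ is tempered at one place outside $S$ and that $L^S(s,\sigma,\std)$ has no pole at $s=1$. If $L^S(1/2,\sigma,\Spin)\neq0$, then for some $D$ the period $\cP'$ is nonzero on a cuspidal representation nearly equivalent to $\sigma$.
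\end{theorem}

\subsection{Outline}
Section \ref{sec:global} sets up the two trace formulas. Sections \ref{sec:fourier} and \ref{sec:hecke} carry out the first two local steps, and Section \ref{sec:spectral} derives the spectral identity. Section \ref{sec:ram} contains the third step and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:sp} is proved in Section \ref{sec:sp}.

\section{Global constructions}\label{sec:global}
\subsection{Groups and embeddings}
Fix $n\ge2$. For a quaternion algebra $E$, write $\tr$ and $\nr$ for the reduced trace and norm on matrices over $E$, $X^*$ for the conjugate transpose, and $\Herm_n$ for the Hermitian $n\times n$ matrices. Consider the identity component of
\[\{g\in\GL_{2n}(E): g^*\mm{0}{1}{-1}{0}g=\nu(g)\mm{0}{1}{-1}{0}\}.\]
Let $G_E^1$ be the kernel of $\nu$ in this group and $G_E$ its quotient by the center. Then $G=G_{M_2}$ is $\PGSO_{4n}$. For $Y\in\GL_n(E)$ and $A,B\in\Herm_n$, put
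\[\bm(Y,\nu)=\mm{Y}{}{}{\nu Y^{*-1}},\qquad \bm(Y)=\bm(Y,1),\qquad \bn(A)=\mm{1}{A}{}{1},\qquad\bar\bn(B)=\mm{1}{}{B}{1}.\]
Let $U_0\subset\GL_n(E)$ be the upper unitriangular group. Set $U=\bn(\Herm_n)\bm(U_0)$ and
\[\psi_U(\bn(A)\bm(u))=\psi\Big(A_{nn}+\sum_{i<n}\tr u_{i,i+1}\Big).\]
On $\bar U=U^*$ we put $\psi_U(\bar u)=\psi_U(\bar u^*)$. The group $M$ consists of the $\bm(x,\nu)$ with $x=\diag(x_1,\dots,x_n)$, and $\delta$ is the modulus character of $P=MU$. We embed $d\in E^\times$ as the scalar matrix $\bm(d,\nr d)$.

In $G$ we identify $\GL_n(M_2)$ with $\GL_{2n}$, acting on a space with basis $e_1,f_1,\dots,e_n,f_n$. Let $N_0\subset\GL_{2n}$ be the upper unitriangular group. Then $N=\bn(\Herm_n)\bm(N_0)$ is a maximal unipotent subgroup, with generic character
\[\psi_N(\bn(A)\bm(u))=\psi\Big(A_{nn}+\sum_{j<2n}u_{j,j+1}\Big).\]
Here $A_{nn}\in F$ is still the last diagonal entry of a Hermitian $n\times n$ matrix. The $Y$ for which $Y^*Y$ is a scalar form $\GSp_{2n}$, with $e_i,f_i$ as a symplectic basis. The Shalika subgroup $H\subset G$ consists of the elements $\bm(Y,Y^*Y)\bar\bn(B)$, and it has the character $\psi_H=\psi(\sum B_{ii})$. Put $H^1=\bm(\Sp_{2n})\bar\bn(\Herm_n)$.

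Let $\omega$ be the Weil representation of $\Sp_{2n}$ on $\mathcal S(D^n)$, in which $f_i\mapsto f_i+be_i$ acts as multiplication by $\psi(b\nr x_i)$. We regard $\omega$ as a representation of $H^1$. We identify $t\in(F^\times)^n$ with $\diag(t_1,1,\dots,t_n,1)\in\GL_{2n}$, and for $x\in(D^\times)^n$ we write $t_x=(\nr x_1,\dots,\nr x_n)$.

\subsection{Orbital integrals}
Let $F$ be local. For Schwartz functions $f$ on $G_D$, $f'$ on $G$, and $\varphi$ on $D^n$, and for $m=\bm(x,\nu)$ in the Levi subgroup $M$ of $G_D$, define
\begin{align*}
O(f)(m)&=\delta(m)^{-1/2}\int_U\int_{\bar U}f(um\bar u)\psi_U(u)\psi_U(\bar u)\,d\bar u\,du,\\
O(f'\otimes\varphi)(m)&=\delta(m)^{-1/2}|\nr x|\int_U\int_{H^1}f'(u\,\bm(t_x,\nu)h)\,\psi_N(u)\psi_H(h)\,(\omega(h)\varphi)(x)\,dh\,du.
\end{align*}
In the second line $U$ is the subgroup of $G$. The orbits are closed, so the integrals converge absolutely. The factor $|\nr x|$ makes the second one invariant under $(x,\nu)\mapsto(cx,c^2\nu)$ for $c\in F^\times$. As a distribution in $f'$, it transforms by $\psi_N$ under all of $N$. At unramified places the integral points of $U$, $\bar U$, and $H^1$ have volume one.

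\begin{definition}
We say that $f$ and $f'\otimes\varphi$ \emph{match} if $O(f)=O(f'\otimes\varphi)$. We call $f$, respectively $f'$, \emph{regular} if it is a Schwartz function on the open set $UM\bar U\subset G_D$, respectively $\Omega=UMH^1\subset G$.
\end{definition}

If $f'$ is regular, then $O(f'\otimes\varphi)$ is a Schwartz function on $M$. Hence $f'\otimes\varphi$ matches some regular $f$.

\subsection{Unfolding}
Now let $F$ be global, and let $K_f(g_1,g_2)=\sum_\gamma f(g_1^{-1}\gamma g_2)$. Given $d_1,d_2\in D^\times(\A)$, let $r$ be the similitude $x\mapsto d_1xd_2^{-1}$ of $D$, and choose $h_r\in\GSp_{2n}(\A)$ with the same similitude factor. Let $\theta(h,r;\varphi)$ be the similitude theta kernel, as in \cite{HK}. Put
\begin{align*}
J(f;d_1,d_2)&=\int_{[U]}\int_{[\bar U]}K_f(u^{-1}d_1,\bar ud_2)\psi_U(u)\psi_U(\bar u)\,d\bar u\,du,\\
I(f'\otimes\varphi;d_1,d_2)&=\int_{[N]}\int_{[H^1]}K_{f'}(u^{-1},hh_r)\psi_N(u)\psi_H(h)\theta(hh_r,r;\varphi)\,dh\,du.
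\end{align*}
Both converge absolutely, since $K_{|f'|}(g_1,g_2)$ decreases rapidly in $g_2$ when $g_1$ stays in a compact set.

\begin{proposition}\label{prop:geom}
If $f$ and $f'\otimes\varphi$ match at all places and are regular at one place, then $I(f'\otimes\varphi;d_1,d_2)=J(f;d_1,d_2)$.
\end{proposition}
\begin{proof}
Only rational points of the open sets contribute. Suppose first that $d_1=d_2=1$. Then $J=\sum_{m\in M(F)}O(f)(m)$. The $N\times H^1$-orbits in $\Omega$ are represented by the $\bm(t,\nu)$, with stabilizer $N\cap M\cong\mathbf G_a^n$. Integration over $[N\cap M]$ selects the terms $x\in D^n$ of the theta series with $t_x=t$. Thus $I=\sum_{m\in M(F)}O(f'\otimes\varphi)(m)$.

In general we replace $f$ by $f(d_1^{-1}\cdot d_2)$, and $f'\otimes\varphi$ by $f'(\cdot\,h_r)\otimes\omega(h_r,r)\varphi$. With $\lambda=\nr(d_1d_2^{-1})$ and $h_r=\diag(1,\lambda,\dots,1,\lambda)$ we have $t_xh_r=\lambda t_{r^{-1}x}$. It follows that both orbital integrals change by $m\mapsto d_1^{-1}md_2$.
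\end{proof}

Let $\pi$ be a globally generic cuspidal representation of $G(\A)$. Let $S$ be a finite set containing the archimedean places, those of residue characteristic at most $3n$, and those where $\pi$, $\psi$, or $D$ is ramified. Identify $G_D$ with $G$ outside $S$. In $L^2([G])$ and in $L^2([G_D])$, consider the sum of the irreducible subspaces that agree with $\pi$ outside $S$ and have, at each archimedean place, the infinitesimal character of $\pi$ up to conjugation by $\mathrm O_{4n}$. Define $I_\pi$ and $J_\pi$ by replacing the kernels in $I$ and $J$ by their projections to these sums.

\begin{theorem}\label{thm:spectral}
Suppose that $f_v$ and $f'_v\otimes\varphi_v$ are regular and match for $v\in S$, and are the characteristic functions of the integral points for $v\notin S$. Then for all $d_1,d_2\in D^\times(\A)$,
\[I_\pi(f'\otimes\varphi;d_1,d_2)=J_\pi(f;d_1,d_2).\]
\end{theorem}

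\section{Calculation with the Fourier transform}\label{sec:fourier}
In this section $F$ is a $p$-adic field or a finite product of archimedean local fields.

In the archimedean case, a \emph{multiplier} is an element $z$ of the algebra of rapidly decreasing multipliers of \cite[\S2]{BLZZ}. It is a function of the infinitesimal character that vanishes at infinity on the unitary dual. It acts on the Schwartz spaces of both $G$ and $G_D$, with $\tau(zf)=z(\tau)\tau(f)$ for irreducible $\tau$. We call $z$ \emph{invariant} if it is fixed by $\mathrm O_{4n}$ at each place.

In the $p$-adic case, let $\cH_G$ be the spherical Hecke algebra of $G$, which is the representation ring of $\Spin_{4n}(\C)$. Let $\cH^{\std}$ be the subalgebra generated by the exterior powers of the standard representation. These algebras act on Iwahori-invariant functions through the center of the Iwahori--Hecke algebra.

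\begin{proposition}\label{prop:mult}
Let $f$ and $f'\otimes\varphi$ be regular and matching. Then $zf$ and $zf'\otimes\varphi$ match in each of the following cases.
\begin{itemize}
\item[(a)] $F$ is archimedean and $z$ is an invariant multiplier.
\item[(b)] $F$ is $p$-adic, $D$ is split, $f$ and $f'$ are Iwahori bi-invariant, and $z\in\cH^{\std}$.
\end{itemize}
\end{proposition}

\subsection{The linear case}
We treat the two sides together, with the following notation. Here $E_n\in\Herm_n$ is the last diagonal matrix unit.
\[\begin{array}{l|ccccc}
&\mathsf G&\mathsf N&R&\varrho&T'\\\hline
\text{Case I}&\GL_n(D)&U_0&U_0^*&\psi_U&E_n\\
\text{Case II}&\GL_{2n}(F)&N_0&\Sp_{2n}&\omega&1
\end{array}\]
We write $\psi$ for the character $\psi_U$ or $\psi_N$ of $\mathsf N$. Let $\cL$ be the Hilbert space of functions $w$ on $\mathsf G$ with $w(Yr)=\varrho(r)^{-1}w(Y)$ that are square integrable on $\mathsf G/R$. The group $\mathsf G$ acts by left translation.

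If $\Phi$ is a Schwartz function on the matrix algebra, with values in the smooth vectors of $\varrho$, set
\[w_\Phi(Y)=|\nr Y|^n\int_R\varrho(r)\Phi(Yr)\,dr.\]
For Schwartz functions one has $\int|\Phi(Yr)\Phi'(Y)|\,dY\ll\prod_j\max(1,a_j)^{-2n}$, where the $a_j$ are the $2n$ singular values of $r$. Multiplied by a smooth matrix coefficient of $\varrho$, this bound is integrable over $R$. Hence $w_\Phi\in\cL$. By Plancherel's formula, the Fourier transform of $\Phi$ then induces a unitary operator $\cF$ on $\cL$ that commutes with $\mathsf G$. Formally,
\[\cF w(Y)=\int_{\mathsf G}w(X)\,\psi(\tr XY^{-1})\,|\nr XY^{-1}|^n\,d^\times X.\]

Let $\delta_0(x)=\prod_{i<j}|\nr x_i/\nr x_j|^2$. In the two cases define, for $x\in(D^\times)^n$,
\[O_0(w)(x)=\delta_0(x)^{-\frac12}\int_{U_0}w(ux)\psi(u)\,du,\qquad
O_0(w)(x)=\delta_0(x)^{-\frac12}|\nr x|\int_{U_0}w(ut_x)(x)\psi(u)\,du.\]
Let $P_0\subset\mathsf G$ be the mirabolic subgroup, of matrices with last row $(0,\dots,0,1)$. Let $C$ be its unipotent radical.

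\begin{lemma}\label{lem:kir}
There is a unitary isomorphism of $P_0$-representations
\[\cL\cong L^2(\mathsf N\backslash P_0,\psi)\otimes L^2((D^\times)^n),\]
given by $w\mapsto(p\mapsto O_0(pw))$ whenever these integrals converge absolutely. The first factor is irreducible.
\end{lemma}
\begin{proof}
In Case I, $C$ acts freely on a dense open subset of $\mathsf G/R$. In Case II the generic stabilizer has dimension one, and up to conjugation by $P_0$ it acts on $\omega$ by $\psi(b\nr x_n)$. Apply Plancherel's formula on $C$ and, in Case II, Fubini's theorem along $\nr:D\to F$. This gives $\cL=\int_{\widehat C}\cL^\eta\,d\eta$, where $\cL^\eta$ is a space of $(C,\eta)$-equivariant sections and $d\eta$ is Haar measure.

The $P_0$-orbit of $\eta_0=\psi|_C$ has full measure, so $\cL$ is induced from $\cL^{\eta_0}$. The next smaller mirabolic subgroup acts on $\cL^{\eta_0}$, and we repeat the argument with the next column. In Case II the columns alternately have a stabilizer, which imposes $\nr x_i=t_i$, and act freely. The last fiber is $L^2((D^\times)^n)$, and the composite of the partial Fourier transforms is $O_0$. Irreducibility follows from Mackey's theorem at each step.
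\end{proof}

By Schur's lemma, $\cF=1\otimes\cK$ for a unitary operator $\cK$ on $L^2((D^\times)^n)$.

\begin{lemma}\label{lem:kernel}
In both cases there is a constant $c$ such that, for $\alpha\in C_c^\infty((D^\times)^n)$,
\[\cK\alpha(y)=c\int\alpha(x)\Big|\frac{\nr x}{\nr y}\Big|\,\psi\Big(\sum_{i\le n}\tr x_iy_i^{-1}-\sum_{i<n}\tr y_ix_{i+1}^{-1}\Big)\,d^\times x.\]
\end{lemma}
\begin{proof}
Take $w_1,w_2$ attached to functions with compact support in the open orbit. Then
\[\langle\cK O_0(w_1),O_0(w_2)\rangle=\int_{\mathsf N}\langle u^{-1}\cF w_1,w_2\rangle\psi(u)\,du.\]
Write the inner product as an integral over $R$. The resulting integral over $\mathsf N\times R$ converges absolutely. Indeed, the orbits are closed, and along the stabilizer $\mathbf G_a^n$ in Case II the coefficients of $\omega$ are $O(\prod(1+|b_i|)^{-2})$.

Integrate over $\mathsf N$ first. By Fourier inversion, this restricts $XY^{-1}$ to the matrices with $1$ on the subdiagonal and $0$ below it, and leaves the factor $\psi(\tr XY^{-1})$.

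In Case I we may take $X=xh$ with $h\in R$, and $Y=y$. The condition determines $h$, with $h_{i+1,i}=x_{i+1}^{-1}y_i$, and the Jacobian is $\prod_{i<j}|\nr x_j/\nr y_i|^{-2}$. The factors $\psi(\tr XY^{-1})$ and $\varrho(h)^{-1}$ give the stated phase. The remaining powers multiply to $|\nr x/\nr y|$.

In Case II take $X=th$ and $Y=t'$. The condition says that $h$ vanishes below the subdiagonal, that $h_{2i,2i-1}=t_i'$, and that $h_{2i+1,2i}=t_{i+1}^{-1}$. The Jacobian is $\prod|t_i|^{2-2i}|t_i'|^{2n-2i+1}$. Since $h$ is symplectic, each column is determined by the preceding ones up to one parameter. In the basis $e_1,\dots,e_n,f_1,\dots,f_n$ the solutions are
\[h=\mm{1}{a}{}{1}\mm{0}{B}{-{}^tB^{-1}}{0}\mm{1}{b}{}{1},\]
with $a,b$ diagonal. Here $B$ is bidiagonal, with $B_{ii}=-1/t_i'$ and $B_{i+1,i}=1/t_{i+1}$. Translating by the diagonal torus of $\Sp_{2n}$ shows that the induced measure is a constant times $\prod|t_i'|\,da\,db$. The coefficients of $\omega$ are integrable over this set.

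We have $\tr(tht'^{-1})=\sum(a_it_i+b_it_i')$, and $\omega(h^{-1})$ has a kernel proportional to
\[|\det B|^2\,\psi\Big(-\sum_i(a_i\nr x_i+b_i\nr y_i)-\sum_{i,j}B_{ji}\tr(y_ix_j^*)\Big).\]
So the integrals over $a$ and $b$ impose $t=t_x$ and $t'=t_y$, and the last sum becomes the stated phase. Collecting the powers of $|t_i|$ and $|t_i'|$ gives the exponents $1$ and $-1$.
\end{proof}

\subsection{The doubling operator}
Let $G^1$ be $G_D^1$ in Case I and $G_{M_2}^1$ in Case II. Let $\cV$ be the representation of $G^1$ unitarily induced from the representation $\varrho\otimes\psi(\frac12\tr T'B)$ of $\bm(R)\bar\bn(\Herm_n)$. This subgroup is $\bar U$ or $H^1$. For $\xi\in\cV$ and $T\in\Herm_n$ put
\[\xi^T(Y)=|\nr Y|^{\frac12-n}\int_{\Herm_n}\xi(\bn(A)\bm(Y))\,\psi(\tfrac12\tr TA)\,dA.\]
This identifies $\cV$ with $L^2(\Herm_n;\cL)$.

We recall the doubling method \cite{LR,Ya,Ka}. The group $G^1$ is the open orbit in the Lagrangian Grassmannian of the doubled space. For a unitary character $\chi$ of $F^\times$, a section of the degenerate principal series $I(\chi)$ is therefore a function $f$ on $G^1$. In the standard chart of the Grassmannian, the graph of $g=\bn(A)\bm(Y)\bar\bn(B)$ is
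\[Z=\mm{A}{Y}{Y^*}{-B}\in\Herm_{2n},\]
and the section is the function $f^\circ(Z)=f(g)\chi(\nr Y)^{-1}|\nr Y|^{\frac12-2n}$. The normalized intertwining operator $\mathcal M:I(\chi)\to I(\chi^{-1})$ multiplies the Fourier transform of $f^\circ$ at $\mathbf T\in\Herm_{2n}$ by $\chi(\nr\mathbf T)^{-1}$.

The function $|f|$ is integrable against Harish-Chandra's function $\Xi$, and for irreducible tempered $\tau$ one has
\[\tau(\mathcal Mf)=\Gamma(\tau,\chi)\,\tau(f).\]
Here $\Gamma(\tau,\chi)$ is the standard gamma factor $\gamma(\frac12,\tau\times\chi,\psi)$, up to a sign and a factor $\chi(c)$ with $c$ fixed. For archimedean or Iwahori-spherical $\tau$, this gamma factor is that of the Langlands parameter.

\begin{lemma}\label{lem:doubling}
The representation $\cV$ is tempered. The function $\Gamma(\cdot,\chi)$ acts on $\cV=L^2(\Herm_n;\cL)$ through the operators
\[Q_\chi^T=\chi(\nr)^{-1}\,\cF^{-1}\,\chi(\Delta_T)^{-1}\,\cF\,\chi(\nr)^{-1},\qquad\Delta_T(Y)=\frac{\nr(1+TYT'Y^*)}{(\nr Y)^2}.\]
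\end{lemma}
\begin{proof}
We claim that coefficients of compactly supported smooth sections are $O(\Xi)$, even with absolute values placed inside the integral over the inducing subgroup. In Case I this holds because $\bar U$ is amenable.

In Case II, the coefficients of $\omega$ are dominated by a positive spherical coefficient $c$ of $L^2(F^{2n}\oplus F^{2n})$. In Cartan coordinates, the product of $c$, $\Xi_{\GL_{2n}}$, and the volume factor of $\Sp_{2n}$ is $\prod a_i^{-1}$ up to logarithms. So $c\,\Xi_{\GL_{2n}}$ is integrable on $\Sp_{2n}$. The two-sided coefficients of $C_c(\GL_{2n})$ are $O(\Xi(g)\Xi(h))$. Hence the dominating representation induces to a tempered representation of $\GL_{2n}$, and parabolic induction gives the claim.

Let $f\in I(\chi)$ be such that the Fourier transform of $f^\circ$ lies in $C_c^\infty(\{\nr\mathbf T\neq0\})$. Then $f^\circ$ and $(\mathcal Mf)^\circ$ are Schwartz functions. Fix a smooth vector of $\varrho$, and let $\xi_f\in\cV$ be obtained by integrating $f$ against it over the inducing subgroup. By the Dixmier--Malliavin theorem, $f=\sum f_i*\alpha_i$ with $f_i\in I(\chi)$ and $\alpha_i\in C_c^\infty(G^1)$. The claim justifies the formula $\xi_f=\sum f_i\cdot\xi_{\alpha_i}$, and so $\xi_{\mathcal Mf}=\Gamma(\cdot,\chi)\xi_f$.

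On the other hand, $\xi_f^T=\chi(\nr)w_\Phi$, where $\Phi$ is the partial Fourier transform of $f^\circ$ in $(A,B)$, evaluated at $(T,T')$. Likewise for $\mathcal Mf$, with $\chi^{-1}$ in place of $\chi$. The operator $\cF$ completes the Fourier transform, and
\[\nr\mm{T}{Y^{*-1}}{Y^{-1}}{-T'}=\Delta_T(Y).\]
This proves the formula on the vectors $\xi_f$, whose span is dense.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mult}}
For a smooth compactly supported function $\kappa$ on the unitary characters of $F^\times$, put $z_\kappa=\int\kappa(\chi)\Gamma(\cdot,\chi)\,d\chi$. Let $\mathcal A$ be the $C^*$-algebra of functions generated by the $z_\kappa$ on the union of the tempered duals of the two groups $G^1$.

In case (a), $z\in\mathcal A$. Indeed, by Stirling's formula and integration by parts, the $z_\kappa$ vanish at infinity in the space of tempered parameters. The zeros and poles of the twisted gamma factors determine a tempered parameter up to $\mathrm O_{4n}$. So the Stone--Weierstrass theorem applies.

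In case (b), $z$ agrees with an element of $\mathcal A$ on Iwahori-spherical representations. Indeed, if such a representation has standard Satake parameter $c$, and $X=q^{it}$, then $\Gamma(\tau,|\cdot|^{it})$ is a fixed monomial times
\[\exp\sum_{k\ge1}\tr(c^k)\,(q^{-k/2}-q^{k/2})\,X^k/k.\]
The coefficients of this series generate $\cH^{\std}$.

Fix $\nu$ and put $T_0=E_n/\nu$. Let $\xi\in\cV$ be the section obtained from the restriction of $f(\bm(1,\nu)\,\cdot)$, or of $f'(\bm(1,\nu)\,\cdot)\otimes\varphi$, to $G^1$. Up to a factor depending only on $\nu$, the orbital integral at $\bm(x,\nu)$ is $O_0(\xi^{T_0})(x)$. It therefore suffices to show that
\begin{equation}\label{eq:flat}
O_0((z\xi)^{T_0})=z^\flat\,O_0(\xi^{T_0})
\end{equation}
for an operator $z^\flat$ that is the same in the two cases.

The operators $Q_\chi^T$ and their adjoints are strongly continuous in $T$, by dominated convergence. A polynomial in the $z_\kappa$ and their conjugates thus gives a strongly continuous family of operators on $\cL$. By Lemma \ref{lem:doubling}, their norms are at most the supremum of the polynomial for almost all $T$, and hence for all $T$. So every $z\in\mathcal A$ gives a strongly continuous family $z^T$, with $(z\xi)^T=z^T\xi^T$ almost everywhere. The right side is continuous in $T$ because the test function is regular. The left side is continuous as a distribution because $z\xi$ comes from a Schwartz function. Hence the equality holds at $T_0$.

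The group $C$ fixes $T_0$, so $z^{T_0}$ decomposes over the fibers $\cL^\eta$. For $\eta$ near $\eta_0$, identify $\cL^\eta$ with $\cL^{\eta_0}$ by an element of $P_0$ near $1$. This moves $T_0$ within its $P_0$-orbit, so the fiber operators are again strongly continuous. The functions $p\mapsto O_0(p\,\xi^{T_0})$ and $p\mapsto O_0(p\,(z\xi)^{T_0})$ are continuous. The same argument now gives the equality on the fiber $\cL^{\eta_0}$.

Finally, $\nr(1+T_0YT'Y^*)=(1+(YT'Y^*)_{nn}/\nu)^2$. The function $(YT'Y^*)_{nn}$ is invariant under $C$ and the smaller mirabolic subgroup, and in both cases it becomes $\nr y_n$ on $(D^\times)^n$. So $Q^{T_0}_\chi$ acts on $\cL^{\eta_0}$ through the second factor in Lemma \ref{lem:kir}, as
\[\chi(\nr)^{-1}\,\cK^{-1}\,\chi\Big(\frac{\nr y}{1+\nr y_n/\nu}\Big)^{2}\,\cK\,\chi(\nr)^{-1}.\]
By Lemma \ref{lem:kernel} this is the same operator in the two cases. Taking polynomials and uniform limits proves \eqref{eq:flat}.\qed

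\section{Calculation with Hecke operators}\label{sec:hecke}
In this section $F$ is $p$-adic with $p>3n$, $\psi$ is unramified, and $D=M_2$, so that $G_D=G$. Let $\varpi$ be a uniformizer of the ring of integers $\cO$, and let $q=|\cO/\varpi|$. Put $K=G(\cO)$ and $K_M=M(\cO)$, and let $\varphi_0$ be the characteristic function of $M_2(\cO)^n$. We prove the following fundamental lemma.

\begin{theorem}\label{thm:fl}
For every $T\in\cH_G$ we have $O(T)=O(T\otimes\varphi_0)$.
\end{theorem}

Write $e_L$ for the probability Haar measure of a compact group $L$. For $m\in M$ put $d(m)=-\log_q\delta(m)$.

\subsection{Parahoric functions}
Let $\mathcal J=U(\cO)K_M\bar U(\varpi\cO)$, a parahoric subgroup. Let $\cH_M$ be the spherical Hecke algebra of $M$; it contains $\cH_G$ by the Satake transform. Call $m\in M$ \emph{dominant} if $mU(\cO)m^{-1}\subset U(\cO)$. Bernstein's homomorphism $\beta$ from $\cH_M$ to the Hecke algebra of $\mathcal J$ is determined by
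\[\beta(b)=\delta(m)^{-1/2}\,e_{U(\cO)}*b*e_{\bar U(\varpi\cO)}\qquad\text{for }b=1_{K_MmK_M},\ m\text{ dominant}.\]
For $T\in\cH_G$, the element $\beta(T)$ is central and $\beta(T)e_K=T$. The module $C_c(\mathcal J\backslash G/K)$ is faithful, and it is free of rank one over $\beta(\cH_M)$.

\begin{proposition}\label{prop:parahoric}
There is a constant $c$ such that $O(\beta(b)\otimes\varphi_0)=c\,O(\beta(b))$ for all $b\in\cH_M$.
\end{proposition}
\begin{proof}
First let $b=1_{K_MmK_M}$ with $m$ dominant. Then $O(\beta(b))$ is a fixed multiple of $b$. The $P$-orbit of the base point of $G/H^1$ is open modulo $\varpi$, with stabilizer $\SL_2^n$. So $\bar U(\varpi\cO)\subset P(\cO)H^1(\cO)$ by Hensel's lemma. Thus $\beta(b)$ is regular in both senses, and in computing $O(\beta(b)\otimes\varphi_0)$ we may omit the factor $e_{\bar U(\varpi\cO)}$. We find a fixed multiple of
\[|\nr x|\int_{\SL_2(F)^n}b(\bm(t_xh,\nu))\,(\omega(h)\varphi_0)(x)\,dh.\]

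This equals $b(\bm(x,\nu))$, by Eichler's commutation relation. To check it, we may take $n=1$ and let $b$ be the characteristic function of the integral matrices with determinant of valuation $k$. Its cosets are represented by $\mm{\varpi^{k-l}}{j}{}{\varpi^l}$, with $j$ taken modulo $\varpi^{k-l}$. Those with $l=0$ contribute $q^k\varphi_0(x)$. For $l>0$, either $\varphi_0(\varpi^{-l}x)=0$, or $l\le k-l$ and the sum over $j$ is a vanishing character sum.

So the proposition holds for dominant $b$. By Proposition \ref{prop:mult}(b), it holds on their $\cH^{\std}$-span. This span is all of $\cH_M$. Indeed, let $\zeta$ be a strictly dominant central element of $M$. Any $b$ has dominant support after multiplication by a power of $\zeta$. Moreover $\zeta^{-1}$ is integral over $\cH^{\std}$, so it lies in $\cH^{\std}[\zeta]$.
\end{proof}

\subsection{Some lemmas}
\begin{lemma}\label{lem:support}
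On the set $\{m\in M:d(m)\ge0\}$, both $O(1_K)$ and $O(1_K\otimes\varphi_0)$ equal $1_{K_M}$.
\end{lemma}
\begin{proof}
Suppose that $g=\bn(A)\bm(Y,\nu)\bar\bn(B)$ lies in $K$, scaled so that $\nu$ is a unit. Then $Y^{-1}$ is integral. For the first integral, $Y\in U_0xU_0^*$, and the leading principal minors of $Y^{-1}$ of even size are the $\nr(x_1\cdots x_i)^{-1}$. For the second, $Y\in U_0t_x\Sp_{2n}$, and the corresponding minors of $(YY^*)^{-1}$ are the squares of these numbers. So $|\nr(x_1\cdots x_i)|\ge1$ for all $i$, and hence $d(m)\le0$.

If equality holds, then all these minors are units, and all factors of $g$ are integral. The two integrals become $1_{K_M}(m)$ and $\varphi_0(x)$, which agree when the $\nr x_i$ are units.
\end{proof}

Let $\cW$ be the space of $(U,\psi_U)$-coinvariants of $C_c(G/K)$, and $\cW'$ the space of $(\bar U,\psi_U)$-coinvariants of $C_c(K\backslash G)$. Convolution followed by $O$ gives a map from
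\[\cT=\cW\otimes_{\cH_G}\cW'\]
to functions on $M$, which we also call $O$.

The space $\cW$ has a basis $w_m=\delta(m)^{-1/2}1_{mK}$, indexed by those $m\in M/K_M$ for which $\psi_U$ is trivial on $mU(\cO)m^{-1}$. In terms of the lattices $\Lambda_i=x_i\cO^2$, this condition reads
\[\Lambda_1\subset\Lambda_2\subset\dots\subset\Lambda_n,\qquad\nr(x_n)/\nu\in\cO.\]
It implies $d(m)\ge0$. Filter $\cW$ by $d(m)$, and filter $\cW'$ and $\cH_G\subset\cH_M$ in the same way.

The leading term of the irreducible character $\chi^G_\lambda\in\cH_G$ is the character $\chi_\lambda^M\in\cH_M$. So $\gr\cH_G$ is the polynomial ring on the elements $c_j=\chi^M_{\omega_j}$, where $\omega_1,\dots,\omega_{2n}$ are the fundamental coweights. We number them so that the simple roots of $M$ have odd index. A coset in $K\varpi^\lambda K/K$ has Levi part of degree at most $d(\varpi^\lambda)$, with equality only on $U(\cO)K_M\varpi^\lambda K$. Hence $\gr\cH_G$ acts on $\gr\cW\subset C_c(M/K_M)$ by convolution on $M$.

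\begin{lemma}\label{lem:free}
The module $\gr\cW$ is free over $\gr\cH_G$.
\end{lemma}
\begin{proof}
Let $v_i$ be the vertex defined by $\Lambda_i$ in the tree $\mathcal B$ of $\mathrm{PGL}_2(F)$. Define $k_i\ge0$ for $i<n$ by $\log_q[\Lambda_{i+1}:\Lambda_i]=\mathrm{dist}(v_i,v_{i+1})+2k_i$, and let $k_n$ be the valuation of $\nr(x_n)/\nu$. The basis of $\gr\cW$ is indexed freely by the $v_i$ and the $k_i$.

The element $c_{2i}$ increases $k_i$ by one. So the $c_{2i}$ form a regular sequence, with quotient $\C[\mathcal B^n]$. On this quotient, $c_{2i-1}$ acts as the sum of the moves of $v_i$ along one edge that increase its distance to $v_{i-1}$ and to $v_{i+1}$, whenever these are defined. The grading is bounded below, so it suffices to show that these $n$ operators have no higher Koszul homology.

Fix a vertex $v_0$ and filter $\C[\mathcal B^n]$ by $\sum_{0\le i<j\le n}\mathrm{dist}(v_i,v_j)$. We may then replace $c_{2i-1}$ by its leading term, the sum of the moves of $v_i$ away from all the other $v_j$.

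Let $\ell_i$ be the distance from $v_i$ to the convex hull of the other vertices, including $v_0$. Such a move increases $\ell_i$ by one and does not change $\ell_j$ for $j\neq i$. Undoing all possible moves gives a well-defined configuration with all $\ell_i=0$, which we call the core. A configuration with a given core is a choice, for each $i$, of a path of length $\ell_i$ without backtracking. The path starts at the $i$th vertex of the core and leaves the hull of the core at once, and the first edges of the paths are distinct. The Koszul complex is a direct sum over the cores and the multidegrees $(\ell_i)$.

In one summand, each index with $\ell_i\ge2$ contributes a tensor factor $\C\hookrightarrow\C^q$, which has no higher homology. Fix the remaining edges of these paths. What is left is the augmented cochain complex of a join of chessboard complexes, one for each vertex of the core. The rows are the $k$ indices with $\ell_i=1$ at that vertex. The columns are the available edges, and there are at least $q+1-n-(n-k)\ge2k-1$ of them. Such a complex has dimension $k-1$ and is $(k-2)$-connected \cite{BLVZ}. So there is cohomology only in the top degree, which is Koszul degree zero.
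\end{proof}

\begin{lemma}\label{lem:unique}
If $t\in\cT$ and $O(t)$ vanishes on $\{d\ge0\}$, then $t=0$.
\end{lemma}
\begin{proof}
Apply the proof of Lemma \ref{lem:support} to $1_{mKm'}$. It shows that $O(w_m\otimes w'_{m'})$ is supported in $\{d\le d(m)+d(m')\}$, and equals $1_{mK_Mm'}$ where equality holds. All degrees in $\cT$ are nonnegative. So it is enough to show that the convolution map
\[\gr\cW\otimes_{\gr\cH_G}\gr\cW'\longrightarrow C_c(M)\]
is injective.

The source is free over $\gr\cH_G$, by Lemma \ref{lem:free} and its image under $g\mapsto g^*$. It therefore embeds in its localization at $c_2c_4\cdots c_{2n}$, which is the free $\cH_M$-module $C_c(M/K_M)\otimes_{\cH_M}C_c(K_M\backslash M)$. The fiber of this module at a general Satake parameter is $\tau\otimes\tau^\vee$, where $\tau$ is the irreducible principal series. An element with zero image in $C_c(M)$ acts by zero on every such $\tau$. It vanishes in a Zariski dense set of fibers, and so it is zero.
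\end{proof}

\subsection{Final computation}
\begin{proof}[Proof of Theorem \ref{thm:fl}]
Let $\iota:\cH_M\to\cH_G$ be holomorphic induction. It is $\cH_G$-linear and sends $\chi^M_\lambda$ to $\chi^G_\lambda$ for dominant $\lambda$. The dual group is simply connected, so $\cH_M$ is free over $\cH_G$ and the pairing $\iota(bb')$ is perfect. (For the torus this is \cite[1.6]{KL}, and the general case follows by transitivity.) Choose dual bases $b_i$ and $b_i'$, and set
\[\mathcal E=\sum_i\beta(b_i)\,e_K\,\beta(b_i').\]
We have $\sum bb_i\otimes b_i'=\sum b_i\otimes b_i'b$ in $\cH_M\otimes_{\cH_G}\cH_M$. So $\mathcal E$ commutes with $\beta(\cH_M)$. Its action on the faithful rank one module above shows that $\mathcal E\in\beta(\cH_M)$.

Write $\equiv$ for equality in the left $(N,\psi_N)$-coinvariants. For dominant $\lambda$, the Casselman--Shalika formulas for $M$ and for $G$ give
\[\beta(\chi^M_\lambda)e_K\equiv q^{\langle\lambda,\rho\rangle}1_{\varpi^\lambda K}\equiv\chi^G_\lambda.\]
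The $\chi^M_\lambda$ with $\lambda$ dominant generate $\cH_M$ over $\cH_G$, so $\beta(b)e_K\equiv\iota(b)$ for all $b$. Since $\sum\iota(b_i)b_i'=1$, it follows that $\beta(T)\mathcal E\equiv T$. Proposition \ref{prop:parahoric} now gives
\[O(T\otimes\varphi_0)=c\,O(\beta(T)\mathcal E)=O(Tt),\qquad t=c\sum_i\beta(b_i)e_K\otimes e_K\beta(b_i')\in\cT.\]
Take $T=1_K$. Lemmas \ref{lem:support} and \ref{lem:unique} show that $t=1_K\otimes1_K$. Hence $O(Tt)=O(T)$ for all $T$.
\end{proof}

\section{Spectral comparison}\label{sec:spectral}
We return to the number field $F$.

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
The standard transfer of $\pi$ to $\GL_{4n}$ is an isobaric sum of distinct self-dual cuspidal representations \cite{CKPSS}. A representation induced from a cuspidal representation of a proper Levi subgroup also has a transfer \cite{CFK}, and this transfer contains some $\tau\boxplus\tau^\vee$. By the Jacquet--Shalika classification, $\pi$ is not nearly equivalent to a constituent of such an induced representation.

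Let $\cH^S$ be the spherical Hecke algebra outside $S$. By \cite[Theorem 1.1 and \S3]{BLZZ}, there is an element $\mu$ of the tensor product of the archimedean multipliers with $\cH^S$ that kills the non-cuspidal spectrum of $G$, at the level of $f'$, and has $\mu(\pi)\neq0$. That theorem does not require the representation to be automorphic. So it applies equally to the finitely many conjugates of $\pi$ under $\mathrm O_{4n}(F_\infty)$. The elements killing the non-cuspidal spectrum form an ideal. Choose one that is nonzero at all these conjugates, and take the product of its conjugates. In this way we may assume that $\mu$ is invariant.

Let $z$ be any element of the tensor product of the invariant multipliers with $\cH^S$. By Proposition \ref{prop:mult}(a) and Theorem \ref{thm:fl}, $z\mu f$ and $z\mu f'\otimes\varphi$ are finite sums of matching functions. They are still regular at the finite places of $S$. So Proposition \ref{prop:geom} gives
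\[I(z\mu f'\otimes\varphi;d_1,d_2)=J(z\mu f;d_1,d_2).\]

The left side involves only cusp forms, and it is an absolutely convergent sum $\sum_{\pi'}z(\pi')\mu(\pi')a_{\pi'}$. For the right side, write $\mu f$ as a finite sum of convolutions. As $[U]$ and $[\bar U]$ are compact, we get a finite sum of terms $\langle z\phi_1,\phi_2\rangle$ with $\phi_i\in L^2([G_D])$.

Thus both sides are integrals of $z$ against finite measures. These live on the space of pairs consisting of a unitary infinitesimal character modulo $\mathrm O_{4n}$ and a unitary character of $\cH^S$. By the Stone--Weierstrass theorem the two measures are equal. Their masses at the point defined by $\pi$ are $\mu(\pi)I_\pi$ and $\mu(\pi)J_\pi$.
\end{proof}

\section{Ramified integrals}\label{sec:ram}
From now on $n=3$.

\subsection{Ginzburg's integral}
Let $E(h,\Phi,s)$ be the Siegel Eisenstein series on $\PGSp_6$, normalized so that $s=0$ is the center. It is holomorphic there. For a cusp form $\phi$ on $G$ put
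\[Z(\phi,\Phi,s)=\int_{[H]}\phi(h)\psi_H(h)E(h,\Phi,s)\,dh.\]

In this section we conjugate $(N,\psi_N)$ by an element of $G(F)$ into a position suited to this integral. Write the quadratic space as $W\otimes F^2$, where $W$ has the symplectic basis $e_i,f_i$ and $F^2$ has a symplectic basis $\epsilon,\epsilon'$. Then $H$ is generated by $\GSp(W)$ and the unipotent radical of the stabilizer of $W\otimes\epsilon$. Let $B=TN$ be the Borel subgroup defined by the isotropic vectors
\[(x_1,\dots,x_6)=(e_1\epsilon,\ e_1\epsilon',\ e_2\epsilon,\ e_2\epsilon',\ e_3\epsilon,\ e_3\epsilon'),\]
and let $x_{-j}$ be the dual vectors. The set $\Omega$ is now the open $B\times H$ double coset.

Let $L=\langle e_1,e_2,f_3\rangle$, and let $H'\subset H$ be the stabilizer of $L\otimes\epsilon=\langle x_1,x_3,x_{-6}\rangle$. It has dimension $30$. Write the Whittaker character as $\exp X\mapsto\psi(\langle\ff,X\rangle)$, where $\ff$ is a sum of negative simple root vectors. We choose it so that $\langle\ff,\cdot\rangle$ restricts on $\mathfrak h'$ to the differential of $\psi_H^{-1}$. The cocharacter $2\rho^\vee$ acts on $e_1,e_2,e_3$ with weights $9,5,1$ and on $\epsilon$ with weight $1$, so it normalizes $H'$ and $H$.

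\begin{proposition}[Ginzburg \cite{Gi}]\label{prop:ginz}
For $\mathrm{Re}(s)\gg0$,
\[Z(\phi,\Phi,s)=\int_{H'(\A)\backslash H(\A)}\psi_H(h)\Phi_s(h)\int_{(H'\cap N)(\A)\backslash H'(\A)}W_\phi(rh)\chi_s(r)\,dr\,dh,\]
where $W_\phi$ is the Whittaker function and $\chi_s$ is $\psi_H$ times a power of the modulus character of $H'$. The product of the unramified local integrals is $L^S(s+\frac12,\pi,\Spin)/b^S(s)$, where the normalizing factor $b^S(s)$ of the Eisenstein series is finite and nonzero at $s=0$. The archimedean integrals continue meromorphically and can be made nonzero at any given point.
\end{proposition}

For comparison of coordinates, here is the order of the unfolding. We have $\mathfrak g=\mathfrak{sp}(W)\oplus(\wedge^2W\otimes\mathfrak{sl}_2)$. Let $a_i$ be the weight of $e_i$, and let $Y(\mu,j)$ be the root group with weight $\mu$ in $\wedge^2W$ and weight $j$ in $\mathfrak{sl}_2$.

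First let $\mu$ range over $\{a_1+a_2,\,a_1-a_3,\,a_2-a_3\}$, and then over $\{a_1-a_2,\,a_1+a_3\}$. Each time, exchange the $Y(-\mu,2)$ for the $Y(\mu,0)$ and expand along the $Y(\mu,-2)$. Next exchange $Y(-a_2-a_3,2)$ for $Y(a_2+a_3,0)$, and the root $-2a_3$ of $\Sp(W)$ for $Y(a_2+a_3,-2)$. Finally expand along $2a_3$. In each of the three expansions, the constant term vanishes by cuspidality and the other terms form a single orbit.

\subsection{Finite places}
Let $F$ be $p$-adic, with no restriction on $p$.

\begin{lemma}\label{lem:krylov}
Suppose that $r\in H'$, that $\xi\in\mathfrak g$ is within $\varepsilon$ of $\ff$, and that $\Ad(r)\xi\in\ff+\mathfrak b$. If $\varepsilon$ is small, then $r\in N\cdot(1+O(\varepsilon))$.
\end{lemma}
\begin{proof}
The vectors $u=r^{-1}x_1$ and $r^{-1}x_3$ lie in $L\otimes\epsilon$. The hypothesis therefore gives $\xi^2u\in L\otimes\epsilon+F\xi u$. Now $\ff u$ lies in $W\otimes\epsilon'$ and has size comparable to that of $u$, while $\ff^2u$ lies in $W\otimes\epsilon$. So the coefficient of $\xi u$ is $O(\varepsilon)$, and $\ff^2u$ is within $O(\varepsilon|u|)$ of $L\otimes\epsilon$. But $\ff^2$ sends $x_1,x_3,x_{-6}$ to nonzero multiples of $x_3,x_5,x_{-4}$. Hence the line $Fu$ is within $O(\varepsilon)$ of $Fx_1$.

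The image under $r^{-1}$ of the standard flag is determined by $u,\xi u,\dots,\xi^4u$. So $r\in B\cdot(1+O(\varepsilon))$. Comparing the coefficients of the negative simple root vectors shows that the torus part is $1+O(\varepsilon)$.
\end{proof}

Let $Z_\ff$ be the centralizer of $\ff$, an abelian unipotent group of dimension six with Lie algebra $\mathfrak z\subset\bar{\mathfrak n}$. Taking $\xi=\ff$ in the lemma gives $H'\cap Z_\ff=1$.

Grade $\mathfrak g$ by $2\rho^\vee$. Choose a graded lattice $\Lambda_{\le0}\subset\mathfrak g_{\le0}$ that is the direct sum of lattices in $\mathfrak h'_{\le0}$, in $\mathfrak z$, and in a complement. Let $\Lambda_+\subset\mathfrak n$ be its dual for $\psi(\langle\ff,[X,Y]\rangle)$, and put $\Lambda=\Lambda_+\oplus\Lambda_{\le0}$. For large $k$, the group $K(k)=\exp(\varpi^k\Lambda)$ has a character that is trivial on $\exp(\varpi^k\Lambda_{\le0})$ and equals $\psi(\varpi^{-2k}\langle\ff,X\rangle)$ at $\exp X$ for $X\in\varpi^k\Lambda_+$.

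Conjugating by $t_k=2\rho^\vee(\varpi^{-k})$ gives a pair $(K_k,\psi_k)$, with $\psi_k$ equal to the Whittaker character on $N\cap K_k$. We use the theorem of Rodier and M{\oe}glin--Waldspurger \cite{MW}, extended to $p=2$ in \cite{Va}. It says that in an irreducible generic representation, for large $k$, the $(K_k,\psi_k)$-eigenspace is a line on which the Whittaker functional is nonzero.

\begin{lemma}\label{lem:howe}
If $k$ is large and $W$ is a $(K_k,\psi_k)$-equivariant Whittaker function, then
\[\int_{(H'\cap N)\backslash H'}W(r)\chi_s(r)\,dr=c_k\,W(1),\]
where $c_k>0$ is independent of $W$ and $s$.
\end{lemma}
\begin{proof}
Suppose that $W(t_krt_k^{-1})\neq0$. Then the left and right characters agree where both are defined. Dualizing, we obtain $\xi=\ff+O(|\varpi|^k)$ with $\Ad(r)\xi\in\ff+\mathfrak b$. By Lemma \ref{lem:krylov}, we may assume modulo $H'\cap N$ that $r=\exp Y$, with $Y\in\mathfrak h'_{\le0}$ of size $O(|\varpi|^k)$.

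Such an $r$ normalizes $K(k)$. The agreement of characters now reads $\psi(\varpi^{-2k}\langle\ff,[Y,X]\rangle)=1$ for $X\in\varpi^k\Lambda_+$. By the choice of $\Lambda$, this forces $Y\in\varpi^k\Lambda$. For these $Y$ the integrand is $W(1)$.
\end{proof}

The vectors just constructed do not come from regular test functions. We will move them into $\Omega$ using $Z_\ff$.

\begin{lemma}\label{lem:lagr}
The group $Z_\ff$ meets $\Omega$.
\end{lemma}
\begin{proof}
Consider the twisted cotangent bundle of $G/H'$,
\[\{(gH',\xi):\Ad(g^{-1})\xi\in\ff+\mathfrak h'^{\perp}\}.\]
The stabilizer of $(1,\ff)$ in $G$ is trivial. So $\mathcal X=NZ_\ff\cdot(1,\ff)$ has dimension $36=\dim G/H'$. Since $\langle\ff,[\cdot,\cdot]\rangle$ vanishes on $\mathfrak n+\mathfrak z$, the variety $\mathcal X$ is Lagrangian.

Let $\mathcal Y$ be the closure of its image in $G/H'$. Over a general point of $\mathcal Y$, the closure of $\mathcal X$ contains a translate $\xi+\mathcal N$ of the conormal space $\mathcal N$. Every $\xi$ occurring in $\mathcal X$ is a nilpotent element of $\ff+\mathfrak b$. Therefore $\mathcal N$ consists of nilpotent elements of $\mathfrak b$, so $\mathcal N\subset\mathfrak n$. The vanishing of $\langle\xi+\eta,\xi+\eta\rangle$ for $\eta\in\mathcal N$ then gives $\langle\ff,\mathcal N\rangle=0$.

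This says that $\mathfrak b$ and $\ff$ are tangent to $\mathcal Y$. They generate $\mathfrak g$, so $\mathcal Y=G/H'$. As $\Omega$ is stable under $N$, the lemma follows.
\end{proof}

\subsection{Archimedean places}
The next lemma follows the method of Shalika and of Aizenbud--Gourevitch \cite{AG}, who treat split real groups. We include a proof in order to cover complex places.

\begin{lemma}\label{lem:arch}
Let $j\neq0$ be a distribution on $G(F_\infty)$ that is finite under the center of the enveloping algebra and transforms on the left by a generic character of $N$. Then its support is Zariski dense.
\end{lemma}
\begin{proof}
We may assume that $j$ is an eigendistribution. Let $\mathcal Y$ be a component of the Zariski closure of its support; it is $N$-stable. Consider the points of the support in $\mathcal Y$ at which this closure is smooth and near which the transversal order $k$ of $j$ is constant. They are Zariski dense in $\mathcal Y$. Near such a point, let $\sigma$ be the transversal symbol of $j$. It is a generalized section of the $k$th symmetric power of the normal bundle, with the same support as $j$.

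Let $z$ be central of degree $l>0$, with leading Harish-Chandra polynomial $p\in S^l(\mathfrak t_\C)$. Since $\mathfrak n$ is tangent to $\mathcal Y$, the symbol of $zj$ in order $k+l$ is $p\sigma$. It vanishes, so $p$ maps to zero in the symmetric algebra of the normal space. The polynomials $p$ have no common zero other than the origin. Hence $\mathfrak t$ is tangent to $\mathcal Y$.

Now the Casimir element acts on $j$ as an element of $U(\mathfrak t_\C)$ plus an element $\ff'\in\bar{\mathfrak n}_\C$, which has a nonzero component in every negative simple root space. The symbol in order $k+1$ shows that $\ff'$ is tangent to $\mathcal Y$. As $\mathfrak b_\C$ and $\ff'$ generate $\mathfrak g_\C$, the variety $\mathcal Y$ is the whole group.
\end{proof}

\subsection{Proof of the main theorem}
Let $\pi$ and $S$ be as in Theorem \ref{thm:main}. Let $\mathcal A_\pi\subset L^2([G])$ be the part unramified outside $S$ of the space used to define $I_\pi$. It is cuspidal, by the start of Section \ref{sec:spectral}. It is stable under complex conjugation, because $-1$ lies in the Weyl group.

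The Whittaker coefficient in the first variable of the projected kernel of $f'$ is a cusp form in the second variable, namely
\[\Psi_{f'}=R(f'^\vee)\lambda,\qquad\lambda=\sum_\phi\overline{W_\phi(1)}\,\phi.\]
Here $f'^\vee(g)=f'(g^{-1})$, the sum is over an orthonormal basis of $\mathcal A_\pi$, and $\lambda$ is a distribution vector.

\begin{proposition}\label{prop:nonzero}
Suppose that $L^S(1/2,\pi,\Spin)\neq0$. Then there are $f'$ and $\Phi$, standard outside $S$, such that $f'_v$ is regular for all $v\in S$ and $Z(\Psi_{f'},\Phi,0)\neq0$.
\end{proposition}
\begin{proof}
Only finitely many globally generic classes $\pi'$ occur in $\mathcal A_\pi$, say $l$ of them. Indeed, by the rigidity theorem of \cite{HL}, each local component of a generic cuspidal representation of $\SO_{12}$ is determined by almost all the others, up to $\mathrm O_{12}$. This bounds the level. By uniqueness of Whittaker models, the $\pi'$-component of $\lambda$ is a pure tensor in a single irreducible subspace.

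For finite $v\in S$, choose a small compact open subgroup of $Z_\ff(F_v)$ that normalizes $K(k)$ and fixes its character for all large $k$. Let $Z_0$ be the product of these groups, with total measure one. For $z\in Z_0$, choose $f'$ at the finite places of $S$ so that $R(f'^\vee)$ is the projection to the $(K_k,\psi_k)$-eigenspace followed by $t_kzt_k^{-1}$. The latter element acts on the eigenline of $\pi'$ by a character $\eta_{\pi'}(z)$.

The Whittaker function of $\Psi_{f'}$, restricted to $G(F_\infty)$, is
\[\sum_{\pi'}c_{\pi'}\,\eta_{\pi'}(z)\,W(\pi'_\infty,f'_\infty),\qquad c_{\pi'}>0.\]
Here $W(\pi'_\infty,f'_\infty)$ is the Whittaker function obtained by applying $f'^\vee_\infty$ to the Whittaker vector of $\pi'_\infty$. The sum of $c_{\pi'}\eta_{\pi'}(z)$ over those $\pi'$ with $\pi'_\infty\cong\pi_\infty$ is a nonzero combination of at most $l$ characters. Comparing its $L^2$ and supremum norms shows that it is nonzero on a set of measure at least $1/l$.

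On the other hand, $f'$ is regular at the finite places of $S$ as soon as $K(k)z^{-1}\subset\Omega$. By Lemma \ref{lem:lagr}, the measure of the set of such $z$ tends to one as $k\to\infty$. Fix $k$ and $z$ satisfying both conditions.

At the finite places of $S$, take $\Phi_v$ supported close to the identity coset. By Lemma \ref{lem:howe} and Proposition \ref{prop:ginz}, $Z(\Psi_{f'},\Phi,s)$ is a nonzero constant times $L^S(s+\frac12,\pi,\Spin)/b^S(s)$ times the archimedean integral of the displayed Whittaker function. We may choose $f'_\infty$ to kill the $\pi'_\infty\not\cong\pi_\infty$ and to give any prescribed $K$-finite vector of $\pi_\infty$. So for suitable $\Phi_\infty$, the distribution $f'_\infty\mapsto Z(\Psi_{f'},\Phi,0)$ is nonzero. By Lemma \ref{lem:arch}, it is nonzero on a regular function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use three facts about the Eisenstein series at $s=0$; see \cite{KR,HK,Ich}.
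\begin{itemize}
\item The local degenerate principal series is spanned by the translates of the sections $\Phi_\varphi(h)=(\omega(h)\varphi)(0)$, with $\varphi\in\mathcal S(D_v^3)$, as $D_v$ runs over the local quaternion algebras.
\item $E(h,\Phi_\varphi,0)=0$ unless the $D_v$ come from a global algebra $D$.
\item In that case $E(hh_r,\Phi_\varphi,0)$ is a nonzero constant times $\int_{[\SO(D)]}\theta(hh_r,r'r;\varphi)\,dr'$. For split $D$, one first applies to $\varphi$ a Hecke operator of $\SO(D_v)$ that acts by $1$ on constants and makes the theta kernel rapidly decreasing in $r'$.
\end{itemize}

Right translation of $f'$ by $H$ preserves regularity. So in Proposition \ref{prop:nonzero} we may take $\Phi=\Phi_\varphi$, for a global $D$ split outside $S$. For $v\in S$ choose a regular $f_v$ matching $f'_v\otimes\varphi_v$.

By Theorem \ref{thm:spectral}, the theta lift of the Shalika coefficient of $\Psi_{f'}$ is $J_\pi(f;d_1,d_2)$. If $D$ is split, this function decreases rapidly on $[PD^\times]^2$, since it is formed from cusp forms. The regularizing Hecke operator then does not change its integral. In all cases we obtain, with a constant $c\neq0$,
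\[\int_{[PD^\times]^2}J_\pi(f;d_1,d_2)\,dd_1\,dd_2=c\,Z(\Psi_{f'},\Phi_\varphi,0)\neq0.\]
The left side applies $\cP$ to the first variable of the projected kernel of $f$. So $\cP$ is nonzero on some $\pi_D$ in the discrete spectrum that agrees with $\pi$ outside $S$.

For split $D$ we have already seen that $\pi_D$ is cuspidal. In general, a square-integrable automorphic representation with a tempered local component is cuspidal.
\end{proof}

\section{The symplectic period}\label{sec:sp}
Let $W_5$ be the Hermitian right $D$-module that is the sum of two hyperbolic planes and $\langle1\rangle$. Its projective similitude group is an inner form of $\PGSp_{10}$. Choose $w^0=(w_1,w_2,w_3)$ with Gram matrix $\diag(0,0,1)$, such that $w_1,w_2$ span a free module of rank two.

Let $U'$ be the unipotent radical of the stabilizer of the flag $w_1D\subset w_1D+w_2D$. The equation $u'w^0=w^0u$ defines a surjection $U'\to U_0$, and $\psi_U$ pulls back to a character $\psi'$ of $U'$. The group $D^\times$ acts by similitudes with $dw_i=w_id$, and it fixes $\psi'$. The period of Wan and Zhang is
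\[\cP'(\phi')=\int_{[PD^\times]}\int_{[U']}\phi'(u'd)\psi'(u')^{-1}\,du'\,dd.\]

\begin{proof}[Proof of Theorem \ref{thm:sp}]
Since $L^S(s,\sigma,\std)$ has no pole at $s=1$, the theta lift of $\sigma$ to $\PGSO_{12}$ is cuspidal and generic \cite{GRS}. Let $\pi$ be a generic constituent. Its Satake parameters come from those of $\sigma$ through $\Spin_{11}\subset\Spin_{12}$ (see \cite{CG}), so $\pi$ and $\sigma$ have the same partial Spin $L$-function. By Theorem \ref{thm:main}, for some $D$ the period $\cP$ is nonzero on the space $\mathcal C$ of cusp forms on $G_D$ nearly equivalent to $\pi$.

The standard $L$-function of these forms is $\zeta^S(s)L^S(s,\sigma,\std)$. It has a pole at $s=1$, because the second factor is nonzero there by the transfer of \cite{CKPSS} and the Jacquet--Shalika nonvanishing theorem. By \cite[\S\S9--10]{Ya}, a cuspidal representation of $G_D^1$ with such a pole has a nonzero theta lift to the isometry group of some Hermitian $D$-module $W$ of rank five.

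These lifts are cuspidal, and so are their lifts back to $G_D$. For the lifts back to the split group, this follows from the start of Section \ref{sec:spectral}. In the other cases, an earlier occurrence in the Witt tower would make $q_v$ an eigenvalue of almost every standard Satake parameter. This contradicts the Jacquet--Shalika bound. Thus no nonzero subrepresentation of $\mathcal C$ is orthogonal to all the similitude lifts $\theta(\phi',\varphi)$ of cusp forms $\phi'$ nearly equivalent to $\sigma$. These lifts therefore span $\mathcal C$, and $\cP(\theta(\phi',\varphi))\neq0$ for one of them.

We compute this period in the Schr\"odinger model $\mathcal S(W(\A)^3)$. Integration over $\bn(\Herm_3)$ selects the $w\in W^3$ with Gram matrix $\diag(0,0,1)$. If $w_1a+w_2b=0$ with $(a,b)\neq0$, then $\psi_U$ is nontrivial on the stabilizer of $w$ in $U_0$, and the term vanishes. So $W\cong W_5$, and by Witt's theorem the remaining $w$ form the orbit of $w^0$ under the isometry group $G'$. Unfolding gives
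\[\cP(\theta(\phi',\varphi))=\int_{U'(\A)\backslash G'(\A)}\cP'(R(g)\phi')\int_{U_0(\A)}\varphi(g^{-1}w^0u)\psi_U(u)^{-1}\,du\,dg.\]
For split $D$ the interchange of integrals is allowed: $w_1$ generates a free module, so the sum over this orbit decreases rapidly on $[PD^\times]$. Hence $\cP'$ is nonzero on a translate of $\phi'$.
\end{proof}

\end{document}
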